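\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}

\title{Finitely many families of $n$-gons tile the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $n$, the $n$-gons which tile the plane, convex or not, form finitely many families, each given by linear equations on the angles and on the sides.
The same holds for sets of $k$ convex polygons, with no assumption on their numbers of sides.
In particular, tiling by a fixed number of convex polygons is decidable.
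We also prove finiteness for face-to-face tilings in every dimension, when the number of facets is bounded, and we show that the tetrahedra which tile space lie on finitely many curves.
\end{abstract}

\section{Introduction}

Which polygons with $n$ sides tile the plane, when translations, rotations and mirror images are allowed? For convex polygons the answer is a finite list: all triangles, all quadrilaterals, 15 families of pentagons and 3 families of hexagons. Each family is given by linear equations on the angles and on the sides. It is natural to ask whether there is such a list when convexity is dropped, or when several polygons are used.

The convex list was begun by Reinhardt in 1918 \cite{Reinhardt}, and its last family was found in 2015 \cite{MMV}. Rao \cite{Rao} showed that it is complete. He reduced the problem to 371 systems of conditions on the angles, and then ran on each of them a computer search, which was observed to terminate.
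Later results suggest that the general case is wild. There is a 13-gon which tiles only non-periodically \cite{hat}. Tiling is undecidable for three polygons \cite{DL}, for two polygons \cite{Stade}, and for finite sets of convex polygons \cite{Dz}. D\v{z}uklevski \cite{Dz}, after Yang and Zhang \cite{YZ}, asked whether it is decidable for a fixed number of convex polygons.

We prove that a finite list always exists. A \emph{protoset} is a finite list of polygons, and its \emph{format} is the list of their numbers of sides. We number the corners and sides of each polygon counterclockwise. The angle at a corner $c$ is $\pi\alpha_c$, and the length of a side $e$ is $\ell_e$. The corner is \emph{reflex} if $\alpha_c>1$. A \emph{family} is the set of all protosets of a given format which satisfy finitely many given equations
$$\sum_c p_c\,\alpha_c=q \qquad\text{or}\qquad \sum_e p_e\,\ell_e=0$$
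with integer coefficients. Tilings need not be periodic or edge-to-edge, and need not use every polygon of the protoset.

\begin{theorem}\label{thm:main}
For all $k\ge1$ and $r\ge0$ there is a finite list of families with the following properties.
\begin{itemize}
\item Every protoset in one of these families tiles the plane.
\item If a protoset of at most $k$ polygons, each with at most $r$ reflex corners, tiles the plane, then one of its sublists belongs to one of these families.
\end{itemize}
\end{theorem}

With $k=1$ and $r=n$, we get that the $n$-gons which tile the plane form finitely many families. With $r=0$, we get that if $k$ convex polygons tile the plane, then those with at most $N(k)$ sides suffice. This extends the classical bound of six sides for one convex polygon. The question of \cite{Dz,YZ} has a positive answer:

\begin{corollary}\label{cor:dec}
For fixed $k$ and $r$, it is decidable whether $k$ polygons with real algebraic coordinates, each with at most $r$ reflex corners, tile the plane. For rational coordinates it is decidable in polynomial time.
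\end{corollary}

The proof uses no computer, and it does not produce the lists. In particular it does not recover the number 15. This limitation cannot be removed in general, since an algorithm computing the list from $(k,r)$ would contradict Berger's theorem \cite{Berger}.

Two things could create infinitely many families: many small angles at one vertex, and many short sides along one segment. We exclude the first by a count of angles. The second does occur. The key point is that most tiles are far from the \emph{ends} of such segments, and that a segment without ends imposes no equation.

In Section~\ref{sec:density}, we reduce to tilings whose vertex types have positive density. In Section~\ref{sec:angles}, we bound these types and the numbers of sides. In Section~\ref{sec:lengths}, we treat the lengths and prove Theorem~\ref{thm:main}. Section~\ref{sec:higher} gives a finite list for face-to-face tilings in every dimension (Theorem~\ref{thm:ff}). Section~\ref{sec:tetra} shows that the tetrahedra which tile space, face-to-face or not, lie on finitely many curves (Theorem~\ref{thm:tetra}).

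\section{Vertex types of positive density}\label{sec:density}

The notions of this section are adapted from \cite{Rao}.

A \emph{polygon} is a closed topological disc bounded by finitely many segments, with no angle equal to $\pi$. Let $\cP=(P_1,\dots,P_k)$ be a protoset. A \emph{tiling} by $\cP$ is a set of pairs $(i,g)$, with $g$ an isometry, such that the \emph{tiles} $g(P_i)$ cover the plane and have disjoint interiors. A \emph{vertex} is a corner of some tile. It is \emph{half} if it lies in the relative interior of a side of another tile, and \emph{full} otherwise.

The \emph{type} of a full vertex is the vector $v$, indexed by the corners of $\cP$, such that $v_c$ is the number of tiles which have their corner $c$ at this vertex. The type of a half vertex is twice this vector. In both cases $v\cdot\alpha=2$. We write $|v|=\sum_c v_c$.

\paragraph{Balanced sets.}
Let $V$ be a set of non-negative integer vectors $v$ with $v\cdot\alpha=2$. It is necessarily finite. We say that $V$ is \emph{balanced} for $\cP$ if there are numbers $\mu_v>0$ and $f_i>0$ such that
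\begin{equation}\label{eq:balance}
\sum_{v\in V}\mu_v\,v_c=f_i\qquad\text{for every $i$ and every corner $c$ of $P_i$.}
\end{equation}
For one pentagon, this is the dual form of the condition which defines the good sets of \cite{Rao}.

\begin{lemma}\label{lem:density}
If $\cP$ tiles the plane, then there are a sublist $\cP'$, a balanced set $V$ for $\cP'$, and a tiling by $\cP'$ in which every vertex has its type in $V$.
\end{lemma}
\begin{proof}
The tilings by $\cP$ form a compact metrizable space for local convergence (this is the compactness behind the extension theorem \cite[\S3.8]{GS}). Translations act continuously on it, so it carries a translation invariant probability measure.

Let $\mu_v$ be the expected number of vertices of type $v$ per unit area, a half vertex being counted with weight $\frac12$. Let $f_i$ be the expected number of copies of $P_i$ per unit area. Counting the corners $c$ in two ways gives \eqref{eq:balance}. Almost surely, no type with $\mu_v=0$ and no polygon with $f_i=0$ appears. We discard these types and polygons.
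\end{proof}

\section{Bounding the balanced sets}\label{sec:angles}

This section proves the following bound, which does not depend on the shapes of the polygons.

\begin{lemma}\label{lem:bound}
For all $k$ and $r$ there is an integer $N$ with the following property. Let $\cP$ have at most $k$ polygons, each with at most $r$ reflex corners, and let $V$ be balanced for $\cP$. Then every polygon of $\cP$ has at most $N$ sides, and $|v|\le N$ for every $v\in V$.
\end{lemma}

Suppose not, and take a sequence $(\cP^j,V^j)$ along which the smallest admissible $N$ tends to infinity. We will find weights on the corners which contradict \eqref{eq:balance}.

After passing to a subsequence, the number of polygons is constant, and so is the number of reflex corners of each polygon. We may also assume that each polygon is either \emph{bounded}, with a constant number of sides, or \emph{unbounded}, with a number of sides tending to infinity.

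The \emph{defect} of a corner is $1-\alpha_c$. The defects of a polygon sum to $2$, so those of its convex corners sum to at most $r+2$. In this section we renumber the corners of each polygon: first the reflex ones, then the convex ones by decreasing defect. The $s$-th convex corner has defect at most $(r+2)/s$. The names of the corners no longer depend on $j$. By diagonal extraction, we assume that $\alpha^j_c$ has a limit $a_c\ge0$ for every $c$.

\paragraph{A finite set of corners.}
Let $S_0$ consist of all corners of the bounded polygons, together with the reflex corners and the first $3(r+2)$ convex corners of the unbounded ones. A corner outside $S_0$ has $\frac23<\alpha^j_c<1$. Thus a type contains at most two such corners, counted with multiplicity.

Given a finite set $S_m\supseteq S_0$, the numbers $w\cdot a$ with $w\in\N^{S_m}$ form an unbounded set which has finitely many points in every bounded interval. Let $\rho_m$ be the least positive number of the form $w\cdot a$ or $w\cdot a-1$. Choose a finite set $S_{m+1}\supseteq S_m$ such that every corner outside $S_{m+1}$ has defect less than $\rho_m/3$, for every $j$. We put $S=S_2$, and we only keep those $j$ for which all corners of $S$ exist.

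The \emph{trace} of $v\in V^j$ is the pair $(w,q)$, where $w\in\N^S$ is the restriction of $v$ to $S$ and $q=|v|-|w|\in\{0,1,2\}$. Since $v\cdot\alpha^j=2$,
\begin{equation}\label{eq:defect}
w\cdot\alpha^j-(2-q)=\text{the total defect of the $q$ corners of $v$ outside $S$.}
\end{equation}
After another diagonal extraction, every pair $(w,q)$ is a trace either for finitely many $j$, or for all large $j$. In the second case we call it \emph{persistent}.

We claim that
\begin{equation}\label{eq:persistent}
w\cdot a=2-q\qquad\text{for every persistent pair $(w,q)$.}
\end{equation}
This is clear if $q=0$. Otherwise, take $v^j\in V^j$ with this trace, and let $q_m$ be the number of its corners outside $S_m$. These numbers depend only on $(w,q)$, and $2\ge q_0\ge q_1\ge q_2\ge1$. So $q_m=q_{m+1}$ for some $m\in\{0,1\}$. The corners of $v^j$ outside $S_m$ are then outside $S_{m+1}$, and their total defect lies between $0$ and $2\rho_m/3$. As in \eqref{eq:defect}, this total defect tends to $w|_{S_m}\cdot a-(2-q_m)$. By the definition of $\rho_m$, the limit is $0$. Hence the right side of \eqref{eq:defect} tends to $0$, which proves the claim.

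\paragraph{The weights.}
By Dickson's lemma, a subset of $\N^S$ has finitely many minimal elements for the coordinatewise order. Apply this, for each $q$, to the set of $w$ such that $(w,q)$ is persistent. Fix $j_0$ such that all these minimal pairs are traces at step $j_0$, and put
$$u_c=\alpha^{j_0}_c-a_c\qquad(c\in S).$$
The sum of $u$ over a bounded polygon is $0$. On the set $Z=\{c\in S:a_c=0\}$ we have $u_c>0$.

By \eqref{eq:defect} and \eqref{eq:persistent}, a minimal pair has $w\cdot u=0$ if $q=0$, and $w\cdot u>0$ if $q>0$. By \eqref{eq:persistent}, every persistent pair is obtained from a minimal one by increasing coordinates in $Z$ only. So there is $\eta>0$ such that
\begin{equation}\label{eq:eta}
w\cdot u\ge q\eta
\end{equation}
for every persistent pair.

The coordinates of the traces outside $Z$ are bounded independently of $j$, since the corresponding angles are bounded below. Therefore
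\begin{equation}\label{eq:finite}
\text{over all $j$, only finitely many distinct traces satisfy $w\cdot u\le2\eta$.}
\end{equation}
For large $j$, the non-persistent ones among them do not occur. Then \eqref{eq:eta} holds for all traces of $V^j$.

\paragraph{The contradiction.}
Put $u_c=-\eta$ for $c\notin S$. For large $j$ we have $v\cdot u\ge0$ for every $v\in V^j$. By \eqref{eq:balance},
$$\sum_{v\in V^j}\mu_v\,(v\cdot u)=\sum_i f_i\sum_{c\in P^j_i}u_c .$$
The last sum is $0$ for a bounded polygon, and tends to $-\infty$ for an unbounded one. So there is no unbounded polygon. Then both sides vanish, and $v\cdot u=0$ for every $v\in V^j$. By \eqref{eq:finite}, $|v|$ is bounded too. This contradicts the choice of the sequence, and Lemma~\ref{lem:bound} is proved.

\section{Conditions on the lengths}\label{sec:lengths}

In this section we fix a format and an integer $N$. We describe tilings by graphs of degree at most $3$, which forget how the two sides of a long segment face each other. We use flags as in \cite{Dress}, and limits of rooted graphs as in \cite{BS}. For earlier work on the role of lines along which a tiling can slide, see Kenyon \cite{Kenyon}.

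\paragraph{Flag graphs.}
A \emph{flag} of a polygon is a side together with one of its two endpoints. It \emph{points} from this endpoint along the side. Take a set of abstract labelled copies of the polygons of the format. A \emph{flag graph} has their flags as nodes, and has edges of three colors:
\begin{itemize}
\item a $0$-edge joins the two flags of each side,
\item a $1$-edge joins the two flags of each corner,
\item the $2$-edges form a partial matching of the flags.
\end{itemize}
A flag is \emph{matched} if it lies on a $2$-edge.

A \emph{fan} is a connected component for the colors $1$ and $2$. We only consider flag graphs with finite fans. A fan is then a cycle, and we call it \emph{full}, or a path between two unmatched flags, and we call it \emph{half}.

Join the two ends of each half fan by an auxiliary edge. A \emph{bank} is a connected component for the $0$-edges and the auxiliary edges. It is a sequence of sides, two consecutive ones being separated by a half fan. The ends of the banks are exactly the matched flags. A bank without ends (a cycle or a two-way infinite path) is \emph{endless}.

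A \emph{seam} is a pair of distinct banks, each with two ends, such that the ends of the first are matched with the ends of the second. A \emph{scheme} is a connected flag graph in which every bank is endless or belongs to a seam. The \emph{equations} of a scheme say that:
\begin{itemize}
\item the angles of each full fan sum to $2\pi$,
\item the angles of each half fan sum to $\pi$,
\item the two banks of each seam have the same total length.
\end{itemize}
They are linear equations in finitely many unknowns, so finitely many of them imply the others. Hence they define a family. We denote by $\cF(z)$ the family of the scheme $z$.

\paragraph{From a scheme to a tiling.}
The next proof is a gluing argument in the manner of Poincar\'e's polygon theorem.

\begin{lemma}\label{lem:glue}
For every scheme $z$, every protoset in $\cF(z)$ tiles the plane.
\end{lemma}
\begin{proof}
Replace each abstract polygon of $z$ by the corresponding polygon of the protoset, and identify the corners of each fan to one point. Each bank becomes a path, which we parametrize by arc length. Glue the two banks of each seam isometrically, matched end to matched end. This is possible since they have the same length. Finally, take two copies of the result, and glue each endless bank to its twin by the identity. Call the resulting space $\Sigma$. Every bank is glued to exactly one other bank, and every polygon meets finitely many others.

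We show that $\Sigma$ is a complete flat surface without boundary. Choose $\delta>0$ such that, in each polygon, the closed discs of radius $\delta$ about the corners are disjoint and cut out sectors. The sectors of a full fan form a flat disc of radius $\delta$. Those of a half fan form a flat half-disc whose diameter runs along a bank.

There is $\varepsilon\in(0,\delta/2)$ such that a point on a side, at distance at least $\delta/2$ from its endpoints, is the center of a half-disc of radius $\varepsilon$ in its polygon. So every point of a bank, at distance at least $\delta$ from the ends of the bank, is the center of a flat half-disc of radius $\varepsilon$ along the bank. This half-disc lies in one polygon or in the half-disc of a half fan. The point of a half fan is at distance more than $\delta$ from the ends of its bank, and so is the point of the opposite bank to which it is glued. Hence every corner is the center of an isometrically immersed disc of radius $\varepsilon$ in $\Sigma$, which covers a neighborhood of it.

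The same then holds, with radius $\varepsilon/2$, for points within $\varepsilon/2$ of a corner. Any other point on a side is at distance at least $\varepsilon/2$ from the endpoints of both sides glued there, so it is the center of two half-discs of some fixed radius $\varepsilon'\le\varepsilon/2$. Every remaining point is within $\varepsilon'/2$ of a side, or is the center of a disc of radius $\varepsilon'/2$ in its polygon. Thus $\Sigma$ is flat, and every geodesic can be extended by $\varepsilon'/2$. So $\Sigma$ is complete.

By the Killing--Hopf theorem, the universal cover of a component of $\Sigma$ is the Euclidean plane. The polygons are simply connected, so they lift to congruent copies. These copies tile the plane.
\end{proof}

The order in which the corners of two opposite banks alternate played no role. This is why no inequalities appear in the definition of a family.

\paragraph{Tame schemes.}
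A scheme with a distinguished flag, the \emph{root}, is \emph{tame} if
\begin{itemize}
\item every fan has at most $N$ corners,
\item for every matched flag at distance $h$ from the root, the bank of this flag has at most $8^{h+1}$ sides.
\end{itemize}
Distances are measured in the flag graph, without auxiliary edges.

Two rooted flag graphs are close if large balls about their roots are isomorphic, with their labels and colors. Since degrees are at most $3$ and there are finitely many labels, the connected rooted graphs of this kind form a compact space. The conditions which a tame scheme imposes on a flag at distance $h$ from the root concern its fan and its seam. They can be read in a ball whose radius depends only on $h$ and $N$. So the tame schemes form a compact space $\cZ$.

\begin{lemma}\label{lem:tame}
If $\cP$ has a tiling with at most $N$ corners at each vertex, then $\cP\in\cF(z)$ for some $z\in\cZ$.
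\end{lemma}
\begin{proof}
Let $G$ be the flag graph of the tiling, in which two flags are matched if they are at the same vertex and point in the same direction. Its full and half fans are the full and half vertices. The sides of a bank follow one another on a line, with their tiles on the same side of the line.

Suppose that the bank of a matched flag is finite. We check that it belongs to a seam. Follow this bank and the bank of the matching flag, which run along opposite sides of one ray. When a side ends in the interior of a side of the other bank, we are at a half vertex, and both banks continue. When two sides end at the same point, their flags there are matched, and both banks stop. So the two banks form a seam, and they have the same length.

Call a matched flag \emph{$M$-long} if its bank has more than $M$ sides, possibly infinitely many. Let $D$ be the largest diameter of a tile, and let $F(t)$ be the number of flags whose vertex lies in the disc of radius $t$ about the origin. The number $F(t)$ has order $t^2$, and $F(t+C)-F(t)=O(t)$ for fixed $C$. So $F(t+C)/F(t)\to1$.

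Assign to each $M$-long flag the first $M$ sides of its bank. A side lies in one bank, which has at most two ends, so it is assigned at most twice. It also carries two flags. Thus the disc of radius $t$ contains at most $F(t+MD)/M$ flags which are $M$-long.

A ball of radius $h$ in $G$ has at most $4^h$ flags, all within Euclidean distance $hD$ of its center. Fix $H$. Call a flag \emph{bad} if, for some $h\le H$, it is at distance $h$ from an $8^{h+1}$-long flag. As $t\to\infty$, the number of bad flags in the disc of radius $t$ is at most
$$(1+o(1))\,F(t)\sum_{h=0}^{H}\frac{4^h}{8^{h+1}}\le\Big(\frac14+o(1)\Big)F(t).$$
So some flag $\varphi_H$ is not bad. In the component of $G$ rooted at $\varphi_H$, the conditions for a tame scheme hold at all flags within distance $H$ of the root.

Let $z$ be a limit point of these rooted graphs as $H\to\infty$. It is a tame scheme. Each of its fans and seams is a copy of a fan or a seam of $G$. Hence $\cP$ satisfies its equations.
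\end{proof}

\paragraph{Results.}
We can now prove the two statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ be given by Lemma~\ref{lem:bound}. Consider one of the finitely many formats with at most $k$ polygons, each with at most $N$ sides.

For $z\in\cZ$, the family $\cF(z)$ is defined by finitely many fans and seams, which can be read in some ball about the root. So $z$ has a neighborhood in which every $z'$ satisfies $\cF(z')\subseteq\cF(z)$. Finitely many of these neighborhoods cover $\cZ$, say those of $z_1,\dots,z_s$. Then
$$\bigcup_{z\in\cZ}\cF(z)=\cF(z_1)\cup\dots\cup\cF(z_s).$$
Our list consists of these families, for all the formats considered. By Lemma~\ref{lem:glue}, their members tile the plane.

Conversely, let $\cP$ be as in the theorem and suppose that it tiles. By Lemmas~\ref{lem:density} and~\ref{lem:bound}, a sublist of $\cP$ has one of these formats, and has a tiling with at most $N$ corners at each vertex. By Lemma~\ref{lem:tame}, it belongs to a family of the list.
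\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dec}]
The lengths $\ell_e$ and the numbers $\zeta_c=\exp(\sqrt{-1}\,\pi\alpha_c)$ are semialgebraic functions of the coordinates. The equation $\sum p_c\alpha_c=q$ defines a union of connected components of the set $\prod\zeta_c^{p_c}=(-1)^q$. So a family is a semialgebraic set defined over $\Q$. By Tarski's theorem, membership in it is decided by the signs of finitely many fixed integer polynomials. For fixed $k$ and $r$, there is a bounded number of sublists and families to test.
\end{proof}

\paragraph{Fewer motions.}
Both results remain true when mirror images are forbidden. They also remain true when only translations are allowed, provided that a family may then require two given flags to point in the same direction.

Indeed, apply Lemma~\ref{lem:density} to the closed set of allowed tilings. In such a tiling, of two matched flags one points clockwise and the other counterclockwise in its polygon. We keep only the schemes with this property. For translations, we also add to the equations that matched flags point in the same direction in the protoset.

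Only Lemma~\ref{lem:glue} needs a change. In the plane built there, the endless banks lift to disjoint lines. A component of their complement is the plane, a half-plane or a strip. Its tiles are connected through matched flags, so after one global isometry they are all placed by allowed motions. Translates of a strip tile the plane, and a tiled half-plane gives a tiled plane by compactness.

\section{Higher dimensions}\label{sec:higher}

Theorem~\ref{thm:main} does not extend as it stands to space. The reason is that a rod, unlike a side, does not separate its neighbors.

\begin{example}
Let $Q$ be a polygon in the interior of the unit square, with an axis of symmetry. Suppose that it has two corners on the axis, of angles $2^\circ$ and $357^\circ$, and that its other angles lie between $10^\circ$ and $350^\circ$. The \emph{washer} is the unit cube with a tunnel $Q\times[0,1]$ removed. The \emph{nail} is the unit cube, its head, with a shank $Q\times[0,L]$ added on top. If $L$ is an integer, a nail and $L$ washers form a box, so the pair tiles space.

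Conversely, consider a tiling. The $3^\circ$ groove of a shank can only be filled by the $3^\circ$ edges of washers threaded on it. The $2^\circ$ groove of a washer can only be filled by shanks lying in its tunnel. So nails appear, and washers are stacked along each shank, starting from its head. If $L$ is not an integer, the last washer contains a second shank, tip to tip with the first, and then $2L$ is an integer. Thus the set of $L$ for which the pair tiles is infinite and discrete. It is not semialgebraic.
\end{example}

However, the finiteness of the conditions on the angles survives. Let $\cP$ be a list of convex polytopes in $\R^d$, $d\ge3$. We replace corners by \emph{ridges}, the faces of dimension $d-2$. A ridge $c$ has dihedral angle $\pi\alpha_c$ and $(d-2)$-volume $\ell_c$.

Consider any tiling by $\cP$. Near almost every point of a ridge, the tiles are wedges with a common axis, together with at most one half-space. Such a point has a type $v$ defined as in Section~\ref{sec:density}, and $v\cdot\alpha=2$. We say that a set $V$ of such vectors is \emph{balanced} if there are $\mu_v>0$ and $f_i>0$ with
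\begin{equation}\label{eq:balanced}
\sum_{v\in V}\mu_v\,v_c=f_i\,\ell_c\qquad\text{for every $i$ and every ridge $c$ of $P_i$.}
\end{equation}
Lemma~\ref{lem:density} holds with the same proof, where we measure the $(d-2)$-volume of the points of type $v$ instead of counting vertices. For tetrahedra, \eqref{eq:balanced} is the criterion of Chentouf and Sun \cite{CS}. It refines the vanishing of the Dehn invariant, due to Debrunner \cite{Debrunner}.

We use two known facts. The first is Schl\"afli's formula \cite{Milnor}: along a smooth path of convex Euclidean polytopes of a fixed combinatorial type, $\sum_c\ell_c\,\alpha_c'=0$.

The second concerns the sets definable in the o-minimal structure $\R_{\mathrm{an}}$ (see \cite{vdD,vdDM}). These include all sets defined by first-order formulas from polynomials and $\arccos$. In a definable family of non-empty sets $Y_T$, one can choose a point of $Y_T$ as a definable function of $T$. Moreover, for large $T$, a definable real function of $T$ is analytic and its derivative has constant sign.

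\begin{lemma}\label{lem:schlafli}
For all $d$, $k$ and $n$ there is an integer $N$ with the following property. If $V$ is balanced for a list of at most $k$ convex $d$-polytopes, each with at most $n$ facets, then $|v|\le N$ for every $v\in V$.
\end{lemma}
\begin{proof}
Suppose that there is a sequence of balanced sets with elements $v_0$ such that $|v_0|\to\infty$. We may assume that the combinatorial types of the polytopes are constant, with $p$ ridges in all. By Carath\'eodory's theorem for cones, there are $v_1,\dots,v_p\in V$ and weights $\mu_0>0$, $\mu_1,\dots,\mu_p\ge0$ such that
\begin{equation}\label{eq:system}
v_h\cdot\alpha=2\quad(0\le h\le p),\qquad \sum_{h=0}^p\mu_h\,(v_h)_c=f_i\,\ell_c\quad(c\text{ a ridge of }P_i).
\end{equation}
After passing to a subsequence, each entry of each $v_h$ is constant or tends to infinity. Call the entries of the second kind \emph{free}. The vector $v_0$ has a free entry.

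We now forget that the entries are integers. Let $Y_T$ be the set of real solutions of \eqref{eq:system} with $\mu_0>0$ and $\mu_h\ge0$, in which the free entries are at least $T$ and the other entries have their constant values. The unknowns are the $v_h$, the $\mu_h$, the $f_i$, and the vertices of polytopes of the given combinatorial types. This is a definable family of non-empty sets.

Choose a point of $Y_T$ definably. For large $T$ it is analytic in $T$. The free entries tend to infinity, so their derivatives are eventually positive. Differentiating the first equations of \eqref{eq:system} and using the second ones, we get
$$0=\sum_h\mu_h\,(v_h\cdot\alpha)'=\sum_h\mu_h\,v_h'\cdot\alpha+\sum_i f_i\sum_{c\in P_i}\ell_c\,\alpha_c'.$$
The last term is $0$ by Schl\"afli's formula. The term before it is positive. This is a contradiction.
\end{proof}

In dimension $d$, a \emph{family} is given by the combinatorial types of the polytopes, by finitely many equations $v\cdot\alpha=2$, and by the requirement that some given combinatorial isomorphisms between facets are isometries.

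\begin{theorem}\label{thm:ff}
For all $d$, $k$ and $n$ there is a finite list of families with the following property. A list of at most $k$ convex $d$-polytopes, each with at most $n$ facets, has a face-to-face tiling of $\R^d$ if and only if one of its sublists belongs to one of these families.
\end{theorem}
\begin{proof}
In face-to-face tilings by a given list, two tiles which meet have finitely many possible relative positions. So these tilings form a closed invariant set, to which the proof of Lemma~\ref{lem:density} applies. By Lemma~\ref{lem:schlafli}, if this set is not empty, then a sublist has a face-to-face tiling whose types satisfy $|v|\le N$. Record these types, and the isomorphisms along which facets are glued in this tiling. They define a family containing the sublist. Only finitely many families arise in this way.

It remains to show that every member of such a family tiles. Replace each tile of the tiling by the corresponding polytope of this member. We obtain a Euclidean polyhedral complex homeomorphic to $\R^d$. It is complete, since it has finitely many shapes of cells. The total angle around each ridge is $2\pi$.

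We show by induction on $m\ge2$ that the complex is flat along the open faces of codimension $m$. For $m\ge3$, the link of such a face is homeomorphic to the sphere $S^{m-1}$, as in the original tiling. By induction it is locally isometric to the unit sphere. Being compact and simply connected, it is isometric to the unit sphere. Thus the complex is a complete, simply connected, flat manifold, so it is isometric to $\R^d$.
\end{proof}

Here the bound on the number of facets is an assumption. Whether it is automatic for one convex polyhedron in $\R^3$ is a well-known question \cite{Schulte}, which we do not settle.

\section{Tetrahedra}\label{sec:tetra}

The question of which tetrahedra tile space goes back to Aristotle \cite{Senechal}. Three one-parameter families are known \cite{Goldberg}, in a space of shapes of dimension five. In this section tilings need not be face-to-face. We describe a tetrahedron, up to similarity, by its edge lengths $\ell\in\R^6$, with $\sum\ell_c=1$.

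\begin{theorem}\label{thm:tetra}
The tetrahedra which tile space are contained in a semialgebraic set of dimension one, that is, in finitely many points and arcs of algebraic curves.
\end{theorem}

A tetrahedron which tiles has a balanced set $V$. By Lemma~\ref{lem:schlafli}, there are finitely many possibilities for $V$. Fix one, and let $U\subseteq\R^6$ be its linear span. By \eqref{eq:balanced}, the tetrahedron belongs to
$$X=\{\text{tetrahedra with }\ell\in U\text{ and }v\cdot\alpha=2\text{ for all }v\in V\}.$$
As in the proof of Corollary~\ref{cor:dec}, $X$ is semialgebraic. It suffices to show that $\dim X\le1$. Suppose that $\dim X\ge2$. A tetrahedron is determined up to similarity by $\ell$, and also by $\alpha$. So $\dim U\ge3$ and $6-\dim U\ge2$.

\paragraph{The case $\dim U=4$.}
The vectors $\alpha$ of $X$ then cover an open subset of an affine plane defined over $\Q$, in which rational points are dense. But by Kedlaya, Kolpakov, Poonen and Rubinstein \cite[Theorem 1.8]{KKPR}, the tetrahedra with $\alpha\in\Q^6$ consist, up to relabelling, of 59 sporadic ones and of two families for which $\alpha$ lies on a line. This is a contradiction.

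\paragraph{The case $\dim U=3$.}
Now $X$ contains an open disc in the plane $\Pi=\{\ell\in U:\sum\ell_c=1\}$. Let $\Omega$ be the connected component, containing this disc, of the set of non-degenerate tetrahedra in $\Pi$. By analyticity, $\Omega\subseteq X$. Since $V$ spans $U$, the linear form
\begin{equation}\label{eq:m}
m(\ell)=\sum_c(1-\alpha^*_c)\,\ell_c\qquad(\ell\in U)
\end{equation}
is the same for all angle vectors $\alpha^*$ of tetrahedra of $\Omega$, and for all limits of such vectors.

For $\ell\in\Omega$, the classical formula for the mean width says that $m(\ell)$ is four times the mean width of the tetrahedron. For a planar convex set, four times the mean width in $\R^3$ is the perimeter. Let $a_1,\dots,a_4$ be the perimeters of the faces, and let $b_1,b_2,b_3$ be the lengths of the three cycles of four edges. On $\Omega$ we have
$$x_i:=m-a_i>0,\qquad y_j:=b_j-m>0 .$$
The first inequality is the strict monotonicity of the mean width. For the second, the width in any direction is at most half of the length of the projected cycle, strictly so when the projection turns back four times, and we average over directions. The twelve forms $x_i+y_j=b_j-a_i$ are the differences between the two sides of the twelve triangle inequalities.

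A boundary point of $\Omega$ describes four coplanar points. There $m$ is the perimeter of their convex hull, so some $x_i$ or $y_j$ vanishes. Hence $\Omega$ is the whole convex set $\{\ell\in\Pi:x_i>0,\ y_j>0\text{ for all }i,j\}$, and it is a bounded polygon.

At a boundary point, three of the four points are collinear. Otherwise $\alpha_c$ would tend to $0$ on the edges of the convex hull and to $1$ on the other edges. By \eqref{eq:m}, some $x_i$ or $y_j$ would then vanish on all of $U$. So at every boundary point, $x_i=y_j=0$ for some $i$ and $j$. It follows that $\Omega$ is a triangle whose side $j$ lies on the line $y_j=0$. After renumbering the faces,
$$x_j=\lambda_j\,y_j\quad\text{with }\lambda_j>0\qquad(j=1,2,3).$$

\begin{lemma}\label{lem:side}
Let $\{j,j',j''\}=\{1,2,3\}$. If $x_4$ is not identically zero on side $j$, then $\lambda_j=1$, and $\lambda_{j'}\lambda_{j''}\,x_4=m$ on side $j$.
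\end{lemma}
\begin{proof}
At an interior point of this side, exactly one triangle inequality is an equality. So we have four distinct points $A,B,C,D$, with $B$ between $A$ and $C$, and with $D$ off the line $AC$. Here $a_j$ is the perimeter of $ACD$, and $b_j$ is the length of the cycle $ABCD$.

Move from this point into $\Omega$ along a segment, with parameter $s$. By Heron's formula, the distance from $B$ to the line $AC$ has order $\sqrt s$. The orthogonal projection of $B$ on the plane $ACD$ depends smoothly on the six lengths, so its distance from $AC$ is $O(s)$. Thus, as $s\to0$, the face $ABC$ becomes perpendicular to the plane of the three other faces. The limit angles are $\pi/2$ at $AB$, $BC$ and $AC$, $0$ at $AD$ and $CD$, and $\pi$ at $BD$. By \eqref{eq:m}, $m=(a_j+b_j)/2$ on $U$. This means that $\lambda_j=1$.

On the side, put $p=|AB|$, $q=|BC|$, $e=|AD|$, $f=|BD|$ and $g=|CD|$. Stewart's relation $p(g^2-f^2)+q(e^2-f^2)=pq(p+q)$ is equivalent, by expansion, to
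$$(q+g-f)(p+e-f)(e+g-p-q)=(p+q+e+g)(p+f-e)(q+f-g).$$
Since $m=p+q+e+g$, this reads $x_{j'}x_{j''}x_4=m\,y_{j'}y_{j''}$.
\end{proof}

The form $x_4$ vanishes identically on at most one side. So we may assume that Lemma~\ref{lem:side} applies to sides $1$ and $2$. Then $\lambda_1=\lambda_2=1$, and $\lambda_3x_4=m$ on these two sides, hence on $\Pi$. Since $m>0$ on the closed triangle, the lemma applies to side $3$ as well, and $\lambda_3=1$. Thus $x_4=m$, that is $a_4=0$, which is absurd. This proves Theorem~\ref{thm:tetra}.

We do not determine the curves, nor which of their points tile.

\end{document}
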